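\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\Tor}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sfp}{\mathsf p}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wh}{\widehat}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Quantum diffusion for the Anderson model\\ up to stretched exponential times}
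\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Anderson model on $\bZ^d$, $d\ge2$, with an i.i.d.\ potential and coupling constant $\la\to0$. We prove that the expected Wigner distribution converges to the solution of a heat equation on the scales $t\sim\la^{-2-\kappa}$, $x\sim\la^{-2-\kappa/2}$ for every $\kappa>0$, if the potential has all moments. With $r$ moments the range is $\kappa<r-2$. For bounded or Gaussian potentials the limit holds on all time scales $\la^{-2}\ll t\le\exp(\la^{-c})$. The initial state is arbitrary in $\ell^2$, and no time average is taken.
\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{sch}
 i\partial_t\psi_t=H\psi_t,\qquad H=H_0+\la V,\qquad \psi_t\in\ell^2(\bZ^d),
\end{equation}
at small coupling $\la>0$. Here $(H_0\psi)(x)=d\,\psi(x)-\frac12\sum_{|y-x|=1}\psi(y)$, and $V$ is multiplication by i.i.d.\ real random variables $v_x$ of mean zero and variance one.

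For $t\sim\la^{-2}$ the limiting dynamics is a linear Boltzmann equation \cite{Sp,EY,Ch}. Erd\H os, Salmhofer and Yau \cite{ESY} went beyond this scale. For $d\ge3$ they derived a heat equation for the expected Wigner distribution at times $\la^{-2-\kappa}$, with $\kappa<1/9800$ in $d=3$. They assume $\bE v_x^3=\bE v_x^5=0$ and $\bE v_x^6<\infty$. The continuum model is treated in \cite{ESYc,He}.

The longest time scale known to us is due to Black, Drogin and Hern\'andez \cite{BDH}. For Gaussian potentials they prove time-averaged diffusive bounds, with high probability, for $\kappa<2/13$ in $d=2$, $\kappa<2/9$ in $d=3$ and $\kappa<1/2$ in $d>12$. They obtain a scaling limit for the resolvent but not for the propagator. Their method was extended to block models in \cite{Fu}. On the spectral side, a recent preprint of OpenAI \cite{OAI} gives a proof of absolutely continuous spectrum at fixed small $\la$, for uniformly distributed $v_x$, $d\ge3$, and an energy interval near the band edge. It leaves diffusion open.

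We prove the heat equation limit of \cite{ESY} in every dimension $d\ge2$, for every $\kappa>0$, and in fact up to times $\exp(\la^{-c})$, provided the tail of $v_x$ is light enough. Under the hypotheses of \cite{ESY} we obtain all $\kappa<4$.

The proof uses no Feynman graphs. We start from an operator in which every site carries the complex self-energy, and we insert the true potential site by site, in random order. By the Ward identity, the squared moduli of the resolvent entries are the conductances of an electrical network on the sites that still absorb. Inserting one potential acts on this network, up to a small and nearly centered error, like the elimination of one vertex. The errors therefore grow only with the logarithm of the volume.

Several ideas in this scheme belong to earlier work, and the closest is \cite{OAI}. That paper also trades artificial damping for true disorder in random order, and it controls the same three quantities as we do: the Laplacian given by the Ward identity, the entrywise square of the resolvent, and the fourth-power row sums. The last of these already drives the argument of \cite{BDH}. The comparison of a randomly ordered elimination with exact Schur complements through a matrix martingale is due to Kyng and Sachdeva \cite{KS}. Flows that exchange damping for disorder are familiar from random matrix theory \cite{SW,YY}. None of the theorems of these papers is used below.

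What we add is: (i) a single sweep with a frozen self-energy, stabilized by a corrector, which works for general distributions, almost all energies in the band, and $d=2$; (ii) a comparison of networks within a factor $1+o(1)$, which identifies the diffusion constant; (iii) a passage from resolvent estimates at one energy to the Wigner distribution at a fixed time; and (iv) a rank argument that removes large values of the potential.

\section{Statement of the main result}

\subsection{Notations}

Let $\Tor^d=\bR^d/\bZ^d$ and $\wh\psi(p)=\sum_xe^{-2\pi ip\cdot x}\psi(x)$. A function on $\Tor^d$ is identified with the corresponding Fourier multiplier. Thus $H_0=e(p)=\sum_j(1-\cos2\pi p_j)$. Put
\[
 \Phi(E)=\int\delta(e(p)-E)\,\rd p,\quad
 \langle u\rangle_E=\frac1{\Phi(E)}\int u(p)\delta(e(p)-E)\,\rd p,\quad
 D_E=\frac{\langle\sin^22\pi p_1\rangle_E}{2\pi\Phi(E)} .
\]
Energies in $(0,2d)\setminus\bZ$ are called {\it regular}. On this set $\Phi$ is smooth and positive. The rescaled Wigner distribution acts on a Schwartz function $\cO$ on $\bR^d\times\Tor^d$ by
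\[
 \langle\cO,W^\e_\psi\rangle=\sum_{y,z\in\bZ^d}\overline{\psi(y)}\psi(z)
 \int\cO\Big(\e\frac{y+z}2,p\Big)e^{2\pi ip\cdot(y-z)}\,\rd p .
\]
This is the definition used in \cite{ESY}. We write $U_\xi$ for multiplication by $e^{2\pi i\xi\cdot x}$ and $|x\rangle$ for the unit vector at $x$. The symbol $\|\cdot\|$ stands for the $\ell^2$ norm and $\|\cdot\|_\infty$ for the supremum norm. For matrices they denote the induced operator norms.

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $d\ge2$ and $0<\nu<1$. Suppose that the time scale $t_\la$ satisfies, as $\la\to0$,
\begin{equation}\label{hyp}
 \la^2t_\la\to\infty,\qquad t_\la\le\exp\big(\la^{-\nu/(2000d)}\big),\qquad
 t_\la\,\bP\big(|v_0|>\la^{\nu-1}\big)\to0 .
\end{equation}
Set $\e=\la/\sqrt{t_\la}$. Let $\psi_t$ solve \eqref{sch} with $\psi_0\in\ell^2(\bZ^d)$, and let $f$ solve
\[
 \partial_Tf(T,X,E)=D_E\,\Delta_Xf(T,X,E),\qquad f(0,X,E)=\delta(X)\,\langle|\wh\psi_0|^2\rangle_E .
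\]
{\rm(a)} For every Schwartz function $\cO$, uniformly for $T$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{limit}
 \lim_{\la\to0}\bE\,\langle\cO,W^\e_{\psi_{Tt_\la}}\rangle=\iint\cO(X,p)f(T,X,e(p))\,\rd X\,\rd p .
\end{equation}
{\rm(b)} If $\psi_0=|0\rangle$ and $\cO$ depends only on $X$, then for each $T>0$ the limit \eqref{limit} also holds in probability, without the expectation.
\end{theorem}

\noindent{\it Remarks.}
(i) For $t_\la=\la^{-2-\kappa}$ we have $\e=\la^{2+\kappa/2}$, the scaling of \cite{ESY}. If $\bE|v_0|^r<\infty$ and $0<\kappa<r-2$, then \eqref{hyp} holds for small $\nu$ by Markov's inequality. For bounded or Gaussian potentials one may take any $\la^{-2}\ll t_\la\le\exp(\la^{-1/(4000d)})$. Bernoulli potentials are included.

(ii) The formulation differs from \cite{ESY} in two details. The initial datum contains the normalized shell average, so that the total mass is $\|\psi_0\|^2$. The time $T=0$ is excluded, because $|\wh\psi_0|^2$ need not be constant on energy shells.

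(iii) The exponent in \eqref{hyp} is not optimized. The theorem says nothing about the limit $t\to\infty$ at fixed $\la$. In $d=2$ some upper bound on $t_\la$ is to be expected because of localization, see \cite{OAI2}.

\section{Preparations}

Write $\cO(X,p)=\int e^{2\pi ik\cdot X}u_k(p)\,\rd k$. Then
$\langle\cO,W^\e_\psi\rangle=\int\langle\psi,U_{\e k/2}\,u_kU_{\e k/2}\psi\rangle\,\rd k$, and $\|[U_{\e k/2},u_k]\|\to0$. By dominated convergence, part (a) follows once we show, for fixed $k\in\bR^d$ and smooth $u$, that
\begin{equation}\label{goal}
 \bE\langle\psi_t,U_{\e k}u\,\psi_t\rangle\to\int\langle|\wh\psi_0|^2\rangle_E\langle u\rangle_E\,e^{-T\Omega(E)}\Phi(E)\,\rd E,
 \qquad\Omega(E):=4\pi^2D_E|k|^2 .
\end{equation}
Here $t=Tt_\la$, and the convergence is to be uniform in $T\in[T_1,T_0]\subset(0,\infty)$. Both sides are continuous in $\psi_0$, uniformly in $\la$, so we take $\psi_0$ finitely supported.

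\subsection{Truncation}\label{sec:trunc}

Let $L=\lceil t_\la^3\rceil$, $\Lambda=(\bZ/L\bZ)^d$ and $N=L^d$. Expand $e^{-itH}\psi_0$ in powers of $H_0$, in the interaction picture with respect to $\la V$. The term of order $n$ has norm at most $\|\psi_0\|(2dt)^n/n!$ and is supported within distance $n$ of the support of $\psi_0$. Cut the series at $n=t_\la^2$. This shows that the solutions on $\bZ^d$ and on $\Lambda$ agree, up to $o(1)$ in norm, with one vector supported in $|x|\le Ct_\la^2$. We may thus work on $\Lambda$ and replace $\e k$ by a nearest point $\xi$ of $L^{-1}\bZ^d$.

Let $H'$ be obtained from $H$ by setting to zero all $v_x$ with $|v_x|>\la^{\nu-1}$.

\begin{lemma}
For $t\le T_0t_\la$ we have
$\bE\big\|(e^{-itH}-e^{-itH'})|x\rangle\big\|^2\le Ct_\la\,\bP(|v_0|>\la^{\nu-1})$.
\end{lemma}

\pf Let $\eta=1/t_\la$ and $z=E+i\eta$. For $\alpha\in\bR$ and $\alpha'\in\operatorname{spec}H'\subset[-1,2d+1]$, the range $|E-\alpha'|\le\eta$ alone gives
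\[
 \eta\int_{-2}^{2d+2}\Big|\frac1{\alpha-z}-\frac1{\alpha'-z}\Big|^2\rd E
 \ge\frac{|\alpha-\alpha'|^2}{(|\alpha-\alpha'|+2\eta)^2}\ge c\,|e^{-it\alpha}-e^{-it\alpha'}|^2 .
\]
In terms of eigenvalues and eigenvectors, the Hilbert--Schmidt norm is
$\|F(H)-F(H')\|_{HS}^2=\sum_{i,j}|F(\alpha_i)-F(\alpha_j')|^2|\langle\varphi_i,\varphi_j'\rangle|^2$. Hence
\[
 \|e^{-itH}-e^{-itH'}\|_{HS}^2\le C\eta\int_{-2}^{2d+2}\|(H-z)^{-1}-(H'-z)^{-1}\|_{HS}^2\,\rd E
 \le\frac C\eta\operatorname{rank}(H-H').
\]
The last step holds because the difference of the resolvents has norm at most $2/\eta$ and the same rank as $H-H'$. Take expectations, divide by $N$ and use translation invariance. \qed

By \eqref{hyp} we may replace $H$ by $H'$. Subtracting the mean of its potential only changes the phase of $\psi_t$. The standard deviation of this potential is $(1+o(1))\la$, and we rename it $\la$. Set
\[
 \delta=\la^{\nu/(10d)},\qquad R=\delta^{-12},\qquad\ell=\log N .
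\]
From now on $H=H_0+\theta$ acts on $\ell^2(\Lambda)$, the $\theta_x$ are real and i.i.d., and
\begin{equation}\label{stand}
 \bE\theta_x=0,\quad\bE\theta_x^2=\la^2,\quad|\theta_x|\le\delta^{10},\quad
 \ell\le\delta^{-1/100},\quad\xi\sqrt{t_\la}/\la\to k .
\end{equation}
We always assume that $\la$ is small. Note that $\la^2R^d\le\delta^{10}$, $\la^{1/4}\le\delta$, $L\ge\la^{-6}$ and $|\xi|=o(\la^2)$.

\subsection{Renormalization}

Fix a compact set $\cE$ of regular energies and a number $s>0$. Constants may depend on these, on $d,\nu,k$ and on the test functions. Let
\[
 z=E+i\eta,\qquad E\in\cE,\qquad\eta=s/t_\la=o(\la^2),\qquad G(z)=(H-z)^{-1}.
\]
The function $m=m(E)=\int(e(p)-E-i0)^{-1}\rd p$ is smooth at regular energies, and $\im m=\pi\Phi(E)$. Define
\[
 M=(H_0-z-\la^2m)^{-1},\qquad\gamma=\la^2\im m,\qquad\Gamma=\gamma+\eta,\qquad\rho=\im M_{00}.
\]
Then $\sfp(x)=\Gamma|M_{0x}|^2/\rho$ is a symmetric probability distribution on $\Lambda$. We put
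\[
 q(p)=\Gamma\,(1-\wh\sfp(p)),\qquad p\in L^{-1}\bZ^d/\bZ^d .
\]
The following lemma contains all that we need about the dispersion relation. It is proved in the Appendix.

\begin{lemma}\label{free}
Uniformly in $E\in\cE$:

{\rm(i)} $|M_{xy}|\le C(1+|x-y|)^{-1/6}$ and $|M_{xx}-m|\le C\la^2$;

{\rm(ii)} the matrix with entries $\la^2(M_{xy})^2$ has norm at most $C\la^{1/4}$;

{\rm(iii)} $q(p)\ge c\min\{\la^2,\la^{-2}|p|^2\}$, and $2t_\la q(\xi)\to\Omega(E)$.
\end{lemma}

Since $\la^2\sum_x|M_{0x}|^2\le C$, splitting at $|x|=R$ and using (i) gives
\begin{equation}\label{M4}
 \la^2\sum_x|M_{0x}|^4\le C\la^2R^d+CR^{-1/3}\le C\delta^4 .
\end{equation}

\section{The proof of the Main Theorem}

We deduce Theorem \ref{main} from three statements. The first one describes the resolvent.

\begin{theorem}[Local law and diffusion profile]\label{res}
Let $\cP_{xy}=\eta|G(z)_{xy}|^2$. For each $E\in\cE$, with probability at least $1-N^{-50}$,
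\begin{equation}\label{ll}
 \max_{x,y}|G(z)_{xy}-M_{xy}|\le\delta,\qquad
 \Big\|\cP-\frac{\pi\Phi(E)\,\eta}{\eta+q}\Big\|\le C(\delta^{1/2}+\eta\la^{-2}).
\end{equation}
\end{theorem}

Apply the second bound to the vector $e^{2\pi i\xi\cdot x}$. Translation invariance, Lemma \ref{free}(iii) and the deterministic bound $\|\cP\|\le\eta^{-1}\le N$ give
\begin{equation}\label{prof}
 \sum_x\eta|G(z)_{x0}|^2e^{2\pi i\xi\cdot x}\to\pi\Phi(E)\frac{2s}{2s+\Omega(E)}
 \qquad\mbox{in }L^2(\bP),\mbox{ uniformly in }E\in\cE.
\end{equation}

The other two statements concern the correlation function
\[
 \cC_t(u',u)=\cT\big((U_\xi u')^*e^{itH}\,U_\xi u\,e^{-itH}\big),\qquad\cT(X):=N^{-1}\bE\operatorname{tr}X .
\]
For continuous $u,u'$ the Schwarz inequality yields
\begin{equation}\label{CS}
 \limsup_{\la\to0}\,\sup_t|\cC_t(u',u)|\le\|u'\|_{L^2(\Tor^d)}\|u\|_{L^2(\Tor^d)} .
\end{equation}

\begin{theorem}[Functions of the energy diffuse]\label{slow}
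For continuous $h,h'$, uniformly in $T\in[0,T_0]$,
\[
 \cC_{Tt_\la}(h'\circ e,h\circ e)\to\int\overline{h'(E)}h(E)e^{-T\Omega(E)}\Phi(E)\,\rd E .
\]
\end{theorem}

\begin{theorem}[All other modes relax]\label{fast}
Let $u'$ be continuous. Let $u$ be smooth, suppose that $e(p)$ is regular on the support of $u$, and that $\langle u\rangle_E=0$ for all regular $E$. Then $\cC_{Tt_\la}(u',u)\to0$ uniformly in $T\in[T_1,T_0]$.
\end{theorem}

\noindent{\it Proof of Theorem \ref{main}{\rm(a)}.}
The operator $U_\xi^*\,\bE[e^{itH}U_\xi u\,e^{-itH}]$ commutes with translations, so it is a Fourier multiplier. Since $\|U_\xi^*\psi_0-\psi_0\|\to0$, it follows that
\[
 \bE\langle\psi_t,U_\xi u\,\psi_t\rangle=\cC_t(|\wh\psi_0|^2,u)+o(1).
\]
Thus \eqref{goal} is a special case of
\begin{equation}\label{goal2}
 \cC_{Tt_\la}(u',u)\to\int\overline{\langle u'\rangle_E}\,\langle u\rangle_E\,e^{-T\Omega(E)}\Phi(E)\,\rd E .
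\end{equation}
The right side obeys the same bound \eqref{CS}. So it suffices to treat smooth $u,u'$ supported on regular energies. Split each of them into its shell average and a remainder with vanishing shell averages. Theorem \ref{slow} applies to the pair of averages, and Theorem \ref{fast} disposes of the remainder of $u$. Since $H$ is real, $\cC_t(u',u)$ is unchanged under
$(\xi,u'(p),u(p))\mapsto(-\xi,\overline{u(-p)},\overline{u'(-p)})$. Hence Theorem \ref{fast} also disposes of the remainder of $u'$. This proves \eqref{goal2}. \qed

\noindent{\it Proof of Theorem \ref{main}{\rm(b)}.}
The approximations in Section \ref{sec:trunc} hold in mean square norm. It is therefore enough to show that
\[
 \varphi_\la(T):=\langle0|e^{iTt_\la H}U_\xi e^{-iTt_\la H}|0\rangle\to\varphi(T):=\int e^{-T\Omega}\Phi\,\rd E
 \qquad\mbox{in }L^1(\bP).
\]
By Plancherel's theorem,
\[
 \int_0^\infty2se^{-2sT}\varphi_\la(T)\,\rd T=\frac1\pi\int_\bR\sum_x\eta|G(z)_{x0}|^2e^{2\pi i\xi\cdot x}\,\rd E .
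\]
The part $E\notin\cE$ is bounded by $1-\pi^{-1}\int_\cE\im G(z)_{00}\,\rd E$. The expectation of this bound tends to $1-\int_\cE\Phi$, which is small for large $\cE$. By \eqref{prof}, the Laplace transform of $\varphi_\la$ thus converges in $L^1(\bP)$ to that of $\varphi$, for every $s>0$. Exponentials span a dense subspace of $L^1(0,\infty)$ and $|\varphi_\la|\le1$, so the averages of $\varphi_\la$ over any fixed interval converge as well. Finally, translation invariance gives
\[
 \bE|\varphi_\la(T)-\varphi_\la(T')|^2\le2-2\re\cC_{|T-T'|t_\la}(1,1).
\]
By Theorem \ref{slow} the right side tends to $2-2\varphi(|T-T'|)$, locally uniformly. We may therefore shrink the interval to the point $T$. \qed

\section{Network representation}

In this section and the next two, $z$ is fixed.

\subsection{Inserting the potential}

Let $w_1,\dots,w_N$ be a uniformly random ordering of $\Lambda$, independent of $\theta$. Let $\mathcal F_n$ be generated by $(w_j,\theta_{w_j})$, $j\le n$. Put $A_n=\Lambda\setminus\{w_1,\dots,w_n\}$ and
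\[
 G_n=\big(H_0+\theta\,\mathbf 1_{\Lambda\setminus A_n}-\la^2m\,\mathbf 1_{A_n}-z\big)^{-1}.
\]
These matrices are complex symmetric, $G_0=M$ and $G_N=G(z)$. We usually omit the index $n$, write $w=w_{n+1}$, and let $\Delta$ denote the increment from $n$ to $n+1$. The rank one formula reads
\begin{equation}\label{rank1}
 \Delta G_{xy}=-\tau\,G_{xw}G_{wy},\qquad
 \tau=\frac{\theta_w+\la^2m}{1+(\theta_w+\la^2m)G_{ww}} .
\end{equation}

Let $\Lambda'$ be a second copy of $\Lambda$. The {\it vertices} at step $n$ are the elements of $I_n=A_n\sqcup\Lambda'$. They carry the weights $\mu_a=\gamma$ on $A_n$ and $\mu_a=\eta$ on $\Lambda'$. The scalar product and norm with these weights have the subscript $\mu$. A vertex used as an index of $G$ stands for its underlying site. Define
\[
 K_{ab}=\sqrt{\mu_a\mu_b}\;G_{ab},\qquad c_{ab}=|K_{ab}|^2,\qquad a,b\in I .
\]
The Ward identity $G-G^*=2i\,G^*(\eta+\gamma\mathbf 1_A)G$ and the symmetry of $K$ give
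\begin{equation}\label{ward}
 (\overline KK)_{ab}=(K^*K)_{ab}=\im K_{ab},\qquad\|K\|\le1,\qquad\sum_bc_{ab}=\mu_a\im G_{aa}.
\end{equation}
We regard the $c_{ab}$ as conductances. The energy of a real function $f$ is
\[
 Q_n(f)=\frac12\sum_{a,b\in I_n}c_{ab}(f_a-f_b)^2 .
\]

Let $Q_n^\flat$ be the minimum of $Q_n$ over the variable $f_w$, and let $c_w=\sum_{a\ne w}c_{aw}$. Completing the square shows that $Q_n^\flat$ is the energy form on $I_{n+1}$ with conductances $c_{ab}+c_{aw}c_{bw}/c_w$, and that
\[
 Q_n(f)-Q_n^\flat(f)=c_w\Big(f_w-c_w^{-1}\sum_{a\ne w}c_{aw}f_a\Big)^2 .
\]
As in \cite{KS}, we keep these squares and define a form on $\bR^{I_0}$ by
\[
 Z_n=Q_n+\sum_{j<n}(Q_j-Q_j^\flat).
\]
Given $f$ on $I_n$, all the squares can be made to vanish by choosing $f_{w_n},\dots,f_{w_1}$ in this order. Therefore
\begin{equation}\label{Z}
 Z_0=Q_0,\qquad\Delta Z=Q_{n+1}-Q_n^\flat,\qquad Q_n(\phi)=\min\{Z_n(f):f|_{I_n}=\phi\}.
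\end{equation}

\subsection{The initial network}

For $f\in\bR^{I_0}$ let $\tilde f=(\gamma f|_\Lambda+\eta f|_{\Lambda'})/\Gamma$. Let $Pf$ be equal to $\sfp*\tilde f$ on both copies of $\Lambda$. Then $P$ is a self-adjoint Markov operator on $\ell^2(\mu)$, and
\begin{equation}\label{Q0}
 \rho^{-1}Q_0(f)=\langle f,(1-P)f\rangle_\mu
 =\eta'\,\big\|f|_{\Lambda'}-\tilde f\big\|^2+\langle\tilde f,q\tilde f\rangle,\qquad\eta':=\eta\Gamma/\gamma .
\end{equation}
In particular $Q_0$ vanishes only on constants.

\begin{lemma}\label{dec}
Let $Q_0(f)\le1$ and let $f_*$ be the mean of $\tilde f$. Then
\[
 \|f-Pf\|_\mu\le C,\qquad\|Pf-f_*\|_\infty\le C\delta^2 .
\]
If $f$ vanishes on $\Lambda'$, then also $\|Pf\|_\infty\le C\delta^2$.
\end{lemma}

\pf The first bound follows from $(1-P)^2\le2(1-P)$. By the Schwarz inequality in momentum space, \eqref{Q0}, Lemma \ref{free}(iii) and \eqref{M4},
\[
 \|Pf-f_*\|_\infty^2\le\frac CN\sum_{p\ne0}\frac{\wh\sfp(p)^2}{q(p)}
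 \le\frac C{\la^2}\sum_x\sfp(x)^2+\frac{C\la^2}N\sum_{p\ne0}\frac1{|p|^2}
 \le C\delta^4+C\la^2\ell\le C\delta^4 .
\]
Here we used $d\ge2$. If $f=0$ on $\Lambda'$, the first bound provides a site where $|Pf|\le C(\eta N)^{-1/2}\le\delta^2$. This gives the last claim. \qed

\section{Stopping rules}

We monitor the quantities
\[
 \Theta_x=\gamma\sum_{a\in A}|G_{xa}|^4,\qquad g_x=G_{xx}-m,\qquad
 J_{xy}=\la^2(G_{xy})^2\,\mathbf 1(y\in A),\qquad x,y\in\Lambda ,
\]
and write $J_A=\mathbf 1_AJ\mathbf 1_A$. The drift of $g$ is proportional to $Jg$, and $\|J\|_\infty$ need not be small. To compensate for this we introduce a corrector $\sigma$ and a remainder $r$ by
\begin{equation}\label{corr}
 \sigma=0\ \mbox{ at }n=0,\qquad\Delta\sigma=(1-J)^{-1}\big(\Delta g+(\Delta J)\sigma\big),\qquad r=g-(1-J)\sigma .
\end{equation}
With these definitions $\Delta r=(\Delta J)\Delta\sigma$.

We stop at the first $n$ at which one of the following conditions fails:
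\begin{itemize}
\item[(S1)] $|G_{xy}-M_{xy}|\le\delta$ for all $x,y$;
\item[(S2)] $\Theta_x\le\delta^3$ for all $x$;
\item[(S3)] $|Z(f)-Q_0(f)|\le\delta^{1/2}Q_0(f)$ for all $f$;
\item[(S4)] $\|J_A\|\le\delta^{1/2}$;
\item[(S5)] $\|\sigma\|_\infty\le\delta^{6/5}$ and $\|r\|_\infty\le\delta^{7/5}$.
\end{itemize}
Call this time $n_*$, and set $n_*=N$ if no condition ever fails. At $n=0$ we have $\Theta_x\le C\delta^4$, $\|J\|\le C\delta$ and $\|r\|_\infty\le C\la^2$, by \eqref{M4} and Lemma \ref{free}.

\subsection{Bounds before the stopping time}

Let $n<n_*$. Conditions (S1) and \eqref{ward} imply
\begin{equation}\label{basic}
 |G_{xy}|\le C,\qquad|G_{xy}|\le C\delta\ \mbox{ if }|x-y|>R,\qquad
 \la^2\sum_{a\in A}|G_{xa}|^2\le1+C\delta .
\end{equation}
So $\|J\|_\infty\le1+C\delta$, and (S5) gives $\|g\|_\infty\le C\delta^{6/5}$. By (S4) we also have $\|J^{j+1}\|_\infty=\|JJ_A^j\|_\infty\le C\sqrt N\delta^{j/2}$. In the Neumann series we use the first bound for $j\le\ell$ and the second for $j>\ell$. This gives
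\begin{equation}\label{inv}
 \|(1-J)^{-1}\|_\infty\le C\ell .
\end{equation}
Moreover $c_w=\gamma\im G_{ww}-\gamma^2|G_{ww}|^2=\gamma^2\la^{-2}(1+O(\delta))$. In particular all our processes are well defined up to and including step $n_*$.

Let $\bE_\theta$ denote the expectation over $\theta_w$. Expanding \eqref{rank1} and using \eqref{stand}, we find
\begin{equation}\label{tau}
 |\tau|\le C\delta^{10},\qquad\bE_\theta\tau=-\la^2\big(g_w+O(\delta^{10})\big),\qquad
 \bE_\theta\tau^2,\ \bE_\theta|\tau|^2=\la^2\big(1+O(\delta^{10})\big).
\end{equation}

On $\ell^2(A)$ let $\wh G=\la^2(G_{ab})_{a,b\in A}$, and for $x\in\Lambda$ let $\sD_x=\operatorname{diag}(G_{xa})_{a\in A}$. Then
\begin{equation}\label{DG}
 \|\wh G\|\le C,\qquad\|\wh Gu\|_\infty\le C\la\|u\|,\qquad\|\sD_x\wh G\|\le C\delta .
\end{equation}
The first two bounds follow from \eqref{ward} and \eqref{basic}. For the third, separate the sites within distance $R$ of $x$ to get $\|\sD_x\wh Gu\|^2\le C(\la^2R^d+\delta^2)\|u\|^2$.

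The next lemma is an inequality of Nash type.

\begin{lemma}\label{nash}
Let $n<n_*$. If $\phi\ge0$ is supported in $A$ and $\gamma\sum_a\phi_a\le C$, then
\[
 \sum_{a,b\in A}c_{ab}\phi_a\phi_b\le C\delta^{1/2}\|\phi\|_\mu^2+C\delta^2\|\phi\|_\mu .
\]
\end{lemma}

\pf Extend $\phi$ by zero to $I_0$. Let $f\in\bR^{I_0}$ be any function that agrees with $\phi$ on $I_n$; it vanishes on $\Lambda'$. Since $\phi\ge0$, we have $\langle\phi,(1-P)\phi\rangle_\mu\le\|\phi\|_\mu^2$. The Schwarz inequality for $1-P$ and Lemma \ref{dec} give
\[
 \|\phi\|_\mu^2=\langle\phi,(1-P)f\rangle_\mu+\langle\phi,Pf\rangle_\mu
 \le\big(\|\phi\|_\mu+C\delta^2\big)\big(Q_0(f)/\rho\big)^{1/2}.
\]
Hence $Q_0(f)\ge\rho\|\phi\|_\mu^2-C\delta^2\|\phi\|_\mu$. By \eqref{Z} and (S3), $Q(\phi)$ is at least $1-\delta^{1/2}$ times this quantity. On the other hand, \eqref{ward} and (S1) give
$\sum c_{ab}\phi_a\phi_b\le(\rho+\delta)\|\phi\|_\mu^2-Q(\phi)$. \qed

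\subsection{Summing the increments}

For a scalar or matrix $Y$ that depends on $\mathcal F_n$, $w$ and $\theta_w$, put
\[
 \bS Y=\sum_{w\in A}\bE_\theta Y=(N-n)\,\bE[Y\,|\,\mathcal F_n].
\]
We say that $Y$ {\it has size} $\alpha$ if
\[
 \|Y\|\le C\alpha,\qquad\|\bS Y\|\le C\alpha,\qquad\|\bS(Y^*Y)\|+\|\bS(YY^*)\|\le C\alpha^2 .
\]
We call these the jump, drift and variance bounds. A sum of boundedly many terms of size $\alpha$ has size $\alpha$. So does any scalar with $|Y|+\bS|Y|\le C\alpha$.

\begin{lemma}\label{freed}
Let $\alpha$ be deterministic. Let $Y_n$ be square matrices of a fixed dimension at most $2N$, which have size $\alpha$ whenever $n<n_*$. Then $\|\sum_{n<n_*}Y_n\|\le C\alpha\ell$ with probability at least $1-N^{-60}$.
\end{lemma}

\pf We use the matrix Freedman inequality \cite[Corollary 1.3]{Tr}. Consider a martingale of $k\times k$ matrices, started at zero, with differences $X_n$ of norm at most $b$. Let $\mathcal V$ be the larger of the norms of $\sum\bE[X_n^*X_n|\mathcal F_n]$ and $\sum\bE[X_nX_n^*|\mathcal F_n]$. The inequality states that
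\[
 \bP\Big(\Big\|\sum X_n\Big\|\ge y,\ \mathcal V\le v\Big)\le2k\exp\Big(-\frac{y^2/2}{v+by/3}\Big).
\]
Take $X_n=\mathbf 1(n<n_*)(Y_n-\bE[Y_n|\mathcal F_n])$. As $\sum_{n<N}(N-n)^{-1}\le2\ell$, we may choose $b=C\alpha$ and $v=C\alpha^2\ell$, and the conditional means add up to at most $C\alpha\ell$. Now let $y$ be a large multiple of $\alpha\ell$. \qed

One type of increment will occur twice. By \eqref{basic}, \eqref{tau} and \eqref{DG}, for $\mathcal F_n$-measurable $u\in\ell^2(A)$,
\begin{equation}\label{lin}
 \la\|u\|\le C\alpha\quad\Longrightarrow\quad\tau\,G_{xw}(\wh Gu)_w\ \mbox{ has size }\delta\alpha .
\end{equation}
Indeed, the jump is at most $C\delta^{10}\alpha$, the drift is at most $C\delta\la^2\sum_w|G_{xw}||(\wh Gu)_w|\le C\delta\alpha$, and the variance is at most $C\la^2\|\sD_x\wh Gu\|^2\le C\delta^2\alpha^2$.

\section{Error terms: Proof of Theorem \ref{res}}

We estimate the size of each increment for $n<n_*$.

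\subsection{The resolvent entries}

By \eqref{rank1} and \eqref{tau}, the jump of $\Delta G_{xy}$ is at most $C\delta^{10}$. Its drift is at most $C\delta^{6/5}\la^2\sum_w|G_{xw}G_{wy}|\le C\delta^{6/5}$. Its variance is at most $C(\Theta_x\Theta_y)^{1/2}\le C\delta^3$. Thus
\begin{equation}\label{e1}
 \Delta G_{xy}\ \mbox{ has size }\delta^{6/5}.
\end{equation}

\subsection{The fourth-power sums}

Fix $x$. For $a\in A$ put $\phi_a=|G_{xa}|^2$ and $u_a=\phi_a\overline{G_{xa}}$. Removing $w$ from $A$ can only decrease $\Theta_x$. From
$|y+y'|^4\le|y|^4+4|y|^2\re(\bar yy')+C|y|^2|y'|^2+C|y'|^4$ we get $\Delta\Theta_x\le Y$, where
\[
 Y=-4(\im m)\re\big(\tau G_{xw}(\wh Gu)_w\big)
 +C|\tau|^2\phi_w\,\gamma\sum_{a\in A}\phi_a|G_{aw}|^2+C|\tau|^4\phi_w^2\Theta_w .
\]
By \eqref{basic} and (S2), $\la^2\|u\|^2\le C\delta^2\Theta_x+C\la^2R^d\le C\delta^5$. So the first term has size $\delta^{7/2}$ by \eqref{lin}. The other two terms are nonnegative and at most $C\delta^{20}$. Their drift is bounded by
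\[
 C\sum_{a,w\in A}c_{aw}\phi_a\phi_w+C\delta^{20}\le C\delta^{7/2},
\]
where we used Lemma \ref{nash} and $\|\phi\|_\mu^2=\Theta_x\le\delta^3$. Thus
\begin{equation}\label{e2}
 \Delta\Theta_x\ \mbox{ is bounded above by a variable of size }\delta^{7/2}.
\end{equation}

\subsection{The network}

All forms in this subsection vanish on constants. We view them as operators on the Euclidean space $\bR^{I_0}/\bR$ with squared norm $Q_0$. Then $Q\le Z\le2$. Define
\begin{align*}
 S_a(f)&=\sum_{b\in I}c_{ab}(f_a-f_b)^2,&
 S_w^\circ(f)&=\min_{y\in\bR}\sum_{a\in I}c_{aw}(f_a-y)^2,\\
 \Pi_w(f)&=\min_{y\in\bR}\sum_{a\in I\setminus\{w\}}c_{aw}(f_a-y)^2,&
 B_w(f,f')&=\frac12\sum_{a,b\in I}\overline{K_{ab}}K_{aw}K_{bw}(f_a-f_b)(f_a'-f_b').
\end{align*}
For $a,b\ne w$ the new value of $K_{ab}$ is $K_{ab}-\gamma^{-1}\tau K_{aw}K_{bw}$. By \eqref{Z}, $\Delta Z$ is therefore the energy form on $I\setminus\{w\}$ with the signed conductances
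\[
 -2\gamma^{-1}\re\big(\tau\overline{K_{ab}}K_{aw}K_{bw}\big)+\big(\gamma^{-2}|\tau|^2-c_w^{-1}\big)c_{aw}c_{bw}.
\]
The terms of $B_w$ with $a=w$ or $b=w$ add up to $K_{ww}S_w$. The conductances $c_{aw}c_{bw}$ give the form $c_w\Pi_w$. Hence
\begin{equation}\label{dZ}
 \Delta Z=-\frac2\gamma\re(\tau B_w)+2\re(\tau G_{ww})\,S_w+\omega\,\Pi_w,\qquad
 \omega=\frac{c_w|\tau|^2}{\gamma^2}-1 .
\end{equation}

We have $c_{aw}\le C\la^2\mu_a$ and $\sum_ac_{aw}\le C\la^2$. So $S_w^\circ(f)\le C\la^2\min\{\|f\|_\mu^2,\|f\|_\infty^2\}$. Together with Lemma \ref{dec} this gives the last of the bounds
\begin{equation}\label{S}
 0\le\Pi_w\le S_w^\circ\le S_w,\qquad\sum_{a\in I}S_a=2Q\le4,\qquad S_w^\circ\le C\la^2 .
\end{equation}
By \eqref{tau} and \eqref{S}, the second term of \eqref{dZ} has size $\delta^{10}$. For the third term we note that $|\bE_\theta\omega|\le C\delta$, $\bE_\theta|\omega|\le C$ and $\la^2|\omega|\le C\delta^{10}$. By \eqref{S}, its drift is at most $C\delta$, while its jump and its variance are at most $C\delta^{10}$.

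It remains to treat $\gamma^{-1}\re(\tau B_w)$. Multiplying out,
\[
 B_w(f,f')=\sum_af_af_a'K_{aw}(\overline KK)_{aw}-\sum_{a,b}(f_aK_{aw})\overline{K_{ab}}(f_b'K_{bw}).
\]
By \eqref{ward}, $|(\overline KK)_{aw}|\le|K_{aw}|$ and $\|\overline K\|\le1$. Since constants may be subtracted from $f$ and $f'$, we obtain
\begin{equation}\label{B}
 |B_w(f,f')|^2\le4\,S_w^\circ(f)\,S_w^\circ(f').
\end{equation}
By \eqref{S} the jump is at most $C|\tau|$, and the drift is at most $C\delta\|\sum_wS_w\|\le C\delta$. The variance bound $C\delta^2$ will follow from
\begin{equation}\label{var}
 \la^{-2}\sum_{w\in A}\ \sup_{Q_0(f')\le1}|B_w(f,f')|^2\le C\delta^2Q_0(f).
\end{equation}
To prove this, split $f'=Pf'+h$. By Lemma \ref{dec}, $S_w^\circ(Pf')\le C\la^2\delta^4$. By \eqref{B}, the part $Pf'$ thus contributes at most $C\delta^4\sum_wS_w(f)$ to \eqref{var}. For the other part write
\[
 B_w(f,h)=\sum_ah_aK_{aw}F_{aw},\qquad F_{aw}:=\sum_b(f_a-f_b)\overline{K_{ab}}K_{bw}.
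\]
Since $\|h\|_\mu\le C$, the Schwarz inequality gives
$|B_w(f,h)|^2\le C\la^2\sum_a|G_{aw}|^2|F_{aw}|^2$, a bound that no longer depends on $f'$. From \eqref{ward} we have
\[
 \sum_{w\in A}|F_{aw}|^2\le S_a(f),\qquad|F_{aw}|^2\le C\la^2S_a(f).
\]
Use the first of these for $|a-w|>R$ and the second for $|a-w|\le R$. Then
\[
 \sum_{a\in I}\sum_{w\in A}|G_{aw}|^2|F_{aw}|^2\le C(\delta^2+\la^2R^d)\sum_{a\in I}S_a(f)\le C\delta^2Q_0(f).
\]
This proves \eqref{var}, and so
\begin{equation}\label{e3}
 \Delta Z\ \mbox{ has size }\delta .
\end{equation}

\subsection{The entrywise square}

The new matrix $J_A$ is the compression to $A\setminus\{w\}$ of $J_A+Y$, where
\[
 Y=-2\tau\,\sD_w\wh G\sD_w+\la^{-2}\tau^2J_A|w\rangle\langle w|J_A .
\]
Both terms are complex symmetric, so only one of the two variances has to be checked.

By \eqref{basic}, $\la^2\sum_w\|\sD_wu\|^2\le C\|u\|^2$, and the same holds with $\sD_w^*$. Together with \eqref{tau} and \eqref{DG}, this bounds the drift of the first term by $C\delta$ and its variance by $C\max_w\|\sD_w\wh G\|^2\le C\delta^2$. Its jump is at most $C|\tau|$.

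For the second term we use $\|J_A|w\rangle\|^2\le C\la^2$. Its jump is at most $C\delta^{20}$ and its variance is at most $C\delta^{20}\|J_A\|^2$. Its drift is at most $C\|J_A\|^2\le C\delta$. Extending $Y$ by zero to $\ell^2(\Lambda)$, we conclude that
\begin{equation}\label{e4}
 J_A\ \mbox{ is a compression of its initial value plus a sum of increments of size }\delta .
\end{equation}

\subsection{The corrector}

For $x\in\Lambda$ and $a\in A$, formula \eqref{rank1} gives
\begin{equation}\label{dJ}
 \Delta J_{xa}=-2\tau\la^2G_{xw}G_{wa}G_{xa}+\tau^2G_{xw}^2J_{wa}-(1-\tau G_{ww})^2J_{xw}\mathbf 1(a=w).
\end{equation}
Hence $\beta:=\Delta g+(\Delta J)\sigma$ has the components
\[
 \beta_x=G_{xw}^2\Big[-\tau+\tau^2(J\sigma)_w-\la^2(1-\tau G_{ww})^2\sigma_w\Big]-2\tau G_{xw}(\wh G\sD_x\sigma)_w .
\]
The last term has size $\delta^2$ by \eqref{lin}, because $\la\|\sD_x\sigma\|\le C\delta$. By \eqref{tau}, the mean of the square bracket is
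\[
 \la^2\big(g_w+(J\sigma)_w-\sigma_w+O(\delta^{10})\big)=\la^2\big(r_w+O(\delta^{10})\big).
\]
This cancellation is the purpose of \eqref{corr}. The second moment of the bracket is $O(\la^2)$. Therefore
\[
 |\beta_x|\le C\delta^{10},\qquad|\bS\beta_x|\le C\delta^{7/5},\qquad\bS|\beta_x|^2\le C\Theta_x+C\delta^4\le C\delta^3 .
\]
The matrix $(1-J)^{-1}$ is $\mathcal F_n$-measurable. So \eqref{inv} and Minkowski's inequality yield
\begin{equation}\label{dsig}
 |\Delta\sigma_x|\le C\ell\delta^{10},\qquad|\bS\Delta\sigma_x|\le C\ell\delta^{7/5},\qquad\bS|\Delta\sigma_x|^2\le C\ell^2\delta^3 .
\end{equation}
For $\Delta r=(\Delta J)\Delta\sigma$, formula \eqref{dJ} and the Schwarz inequality give
\[
 |\Delta r_x|\le C|\tau G_{xw}|\Big(\la^2\sum_{a\in A}|G_{xa}|^2|\Delta\sigma_a|^2\Big)^{1/2}
 +C(|\tau|^2+\la^2)|G_{xw}|^2\|\Delta\sigma\|_\infty .
\]
This is at most $C\ell\delta^{10}$. The Schwarz inequality for $\bS$, the bound $\bS|\tau G_{xw}|^2\le C$ and \eqref{dsig} also give $\bS|\Delta r_x|\le C\ell\delta^{3/2}$. Thus
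\begin{equation}\label{e5}
 \Delta\sigma_x\ \mbox{ has size }\ell\delta^{7/5},\qquad\Delta r_x\ \mbox{ has size }\ell\delta^{3/2}.
\end{equation}

\subsection{Conclusion}

Apply Lemma \ref{freed} to the processes in \eqref{e1}, \eqref{e2}, \eqref{e3}, \eqref{e4} and \eqref{e5}. There are fewer than $N^3$ of them. With probability at least $1-N^{-50}$ we have, at step $n_*$,
\begin{gather*}
 |G_{xy}-M_{xy}|\le C\ell\delta^{6/5},\qquad\Theta_x\le C\ell\delta^{7/2},\qquad|Z(f)-Q_0(f)|\le C\ell\delta\,Q_0(f),\\
 \|J_A\|\le C\ell\delta,\qquad\|\sigma\|_\infty\le C\ell^2\delta^{7/5},\qquad\|r\|_\infty\le C\ell^2\delta^{3/2}.
\end{gather*}
Since $\ell\le\delta^{-1/100}$, conditions (S1)--(S5) still hold at $n_*$. So $n_*=N$, and (S1) is the first bound in \eqref{ll}.

At step $N$ only the vertices of $\Lambda'$ remain, and
$Q_N(\phi)=\eta\langle\phi,(\operatorname{diag}(\im G_{xx})-\cP)\phi\rangle$. By \eqref{Z} and (S3), this agrees within a factor $1\pm\delta^{1/2}$ with
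\[
 \min\{Q_0(f):f|_{\Lambda'}=\phi\}=\rho\,\Big\langle\phi,\frac{\eta'q}{\eta'+q}\,\phi\Big\rangle .
\]
The minimum was computed from \eqref{Q0}, in which $\tilde f$ is a free variable. Finally, $\eta'/\eta=1+O(\eta\la^{-2})$, and both $\rho$ and $\im G_{xx}$ equal $\pi\Phi(E)+O(\delta)$. The second bound in \eqref{ll} follows. \qed

\section{The main term: Proof of Theorem \ref{slow}}

By \eqref{CS} we may assume that $h,h'$ are compactly supported in the regular energies. Since $\|H-H_0\|\to0$, we can replace $h(H_0)$ and $h'(H_0)$ by $h(H)$ and $h'(H)$. Let $\alpha_i,\varphi_i$ be the eigenvalues and eigenvectors of $H$, and put $F=\overline{h'}h$. Up to $o(1)$, uniformly in $T$, the correlation function equals
\[
 \Psi_\la(T)=\frac1N\,\bE\sum_{i,j}|\langle\varphi_i,U_\xi\varphi_j\rangle|^2F(\alpha_j)\,e^{iTt_\la(\alpha_i-\alpha_j)}.
\]
By linearity we may take $F\ge0$. Then $\Psi_\la(T)=\int e^{iT\omega}\pi_\la(\rd\omega)$ for a {\it positive} measure $\pi_\la$. This positivity will remove the time average. Set $\Psi(T)=\int Fe^{-|T|\Omega}\Phi\,\rd E$. The mass of $\pi_\la$ is $\cT(F(H))$, which tends to $\Psi(0)$.

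For real $\alpha,\alpha'$ we have
\[
 \frac\eta\pi\int\frac{F(E)\,\rd E}{(\alpha-\bar z)(\alpha'-z)}=\frac{2\eta\,F(\alpha')}{2\eta-i(\alpha-\alpha')}+o(1),
\]
uniformly in $\alpha,\alpha'$. Indeed, with $F(\alpha')$ in place of $F(E)$ this is exact by the residue theorem. The square of the replacement error is at most $\frac\eta\pi\int|F(E)-F(\alpha')|^2|\alpha'-z|^{-2}\rd E=o(1)$. Consequently, by \eqref{prof},
\begin{equation}\label{lap}
 \int_0^\infty2se^{-2sT}\Psi_\la(T)\,\rd T=\frac\eta\pi\int F(E)\,\cT\big(U_\xi^*G(z)^*U_\xi G(z)\big)\rd E+o(1)
 \to\int\frac{2sF\Phi}{2s+\Omega}\,\rd E .
\end{equation}
The limit is $\int_0^\infty2se^{-2sT}\Psi(T)\,\rd T$. Subtracting the real part of \eqref{lap} from the total mass gives
\[
 \int\frac{\omega^2}{4s^2+\omega^2}\,\pi_\la(\rd\omega)\to\int\frac{\Omega F\Phi}{2s+\Omega}\,\rd E .
\]
The right side vanishes as $s\to\infty$, so the measures $\pi_\la$ are tight as $\la\to0$. By \eqref{lap} and the uniqueness of Laplace transforms, every limit point has Fourier transform $\Psi$. Hence $\pi_\la$ converges weakly, and $\Psi_\la\to\Psi$ locally uniformly. \qed

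\section{Relaxation of the momentum: Proof of Theorem \ref{fast}}

We derive the loss term of the Boltzmann equation from the local law. The gain term is absent because $\langle u\rangle_E=0$.

Choose a real smooth $\chi$, compactly supported in the regular energies, with $\chi(e(p))=1$ on the support of $u$. Take $\cE=\operatorname{supp}\chi$, $\eta=1/t_\la$ and $t\in[T_1t_\la/2,T_0t_\la]$. For bounded $h$ supported in $\cE$ define
\[
 \cU[h]=\frac1{2\pi i}\int h(E)e^{-itz}G(z)\,\rd E .
\]
The spectral theorem gives
\begin{equation}\label{rough}
 \|\cU[h]\|\le C\ell\,\|h\|_\infty .
\end{equation}
For smooth $h$ let $\check h(y)=\frac1{2\pi}\int h(E)e^{iyE}\rd E$. Then
$\cU[h]=e^{-itH}\int_{-t}^\infty e^{-iyH-\eta y}\check h(y)\,\rd y$. Hence, in norm,
\begin{equation}\label{smooth}
 \cU[h]=e^{-itH}h(H)+o(1),\qquad\partial_t\,\cU[h]=-iH\,\cU[h]+o(\la^2).
\end{equation}

Put $X=U_\xi u$ and $Y=(U_\xi u')^*$. Since $\|H-H_0\|\to0$ and $\xi\to0$, we have for smooth $h_1,h_2$
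\begin{equation}\label{move}
 \cT\big(X\,\cU[h_1]\,Y\,\cU[h_2]^*\big)=\cC_t\big(u',(h_1\overline{h_2})(e)\,u\big)+o(1).
\end{equation}
Let $\varrho=\cU[\chi]\,Y\,\cU[\chi]^*$ and $F_t(u)=\cT(X\varrho)$, so that $F_t(u)=\cC_t(u',u)+o(1)$. By \eqref{smooth} and $\|[X,H_0]\|=O(|\xi|)=o(\la^2)$,
\begin{equation}\label{dF}
 \partial_tF_t(u)=-\frac iN\sum_{w\in\Lambda}\bE\,\theta_w\big[(\varrho X)_{ww}-(X\varrho)_{ww}\big]+o(\la^2).
\end{equation}

Fix $w$, and let $\cU^w$ be defined like $\cU$ with $\theta_w$ set to zero. It also satisfies \eqref{rough}, and it is $O(1)$ on fixed smooth functions. For any vector $\phi$ the resolvent identity gives
\begin{equation}\label{one}
 \langle\phi|\,\cU[h]=\langle\phi|\,\cU^w[h]-\theta_w\langle w|\,\cU^w[h\,a_\phi],\qquad a_\phi(E):=\langle\phi|G(z)|w\rangle .
\end{equation}
Consider an energy at which \eqref{ll} holds. For $\phi=|w\rangle$ we have $a_\phi=m+O(\delta)$. For $\phi=X|w\rangle$ or $\phi=X^*|w\rangle$ we have $a_\phi=O(\delta)$. To see this, note that the kernel of $u$ decays rapidly. So we may replace $G(z)$ by $M$, and $U_\xi$ by its value at $w$, at a cost $O(\delta)$. What remains is a Riemann sum, with error $O(\la^{-4}/L)$, for $\int u(p)(e(p)-z-\la^2m)^{-1}\rd p$ or for the same integral with $\bar u$. Both integrals vanish.

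The set of energies at which \eqref{ll} fails has expected measure $O(N^{-50})$, and $\|G(z)\|\le N$ always. This set contributes $O(N^{-40})$ to the expectations below, and we omit it from the notation. By \eqref{rough} and \eqref{one}, for $h\in\{\chi,\chi m\}$,
\begin{align*}
 \langle w|\,\cU[h]&=\langle w|\,\cU^w[h]-\theta_w\langle w|\,\cU^w[hm]+O(|\theta_w|\delta\ell),\\
 \langle\phi|\,\cU[h]&=\langle\phi|\,\cU^w[h]+O(|\theta_w|\delta\ell),\qquad\phi\in\{X|w\rangle,X^*|w\rangle\}.
\end{align*}
The operators $\cU^w[h]$ and $\cU^w[hm]$ are independent of $\theta_w$. Therefore
\[
 \bE\,\theta_w(\varrho X)_{ww}=-\la^2\,\bE\big(\cU^w[\chi m]\,Y\,\cU^w[\chi]^*X\big)_{ww}+O(\la^2\delta\ell).
\]
The same two expansions allow us to drop the superscripts $w$ within this error. By \eqref{move}, the average over $w$ is $-\la^2F_t(m(e)u)+o(\la^2)$. In the same way, the average of $\bE\,\theta_w(X\varrho)_{ww}$ is $-\la^2F_t(\overline m(e)u)+o(\la^2)$. Since $m-\overline m=2\pi i\Phi$, equation \eqref{dF} becomes
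\begin{equation}\label{loss}
 \partial_tF_t(u)=-2\pi\la^2F_t(\Phi(e)u)+o(\la^2).
\end{equation}

Fix $S>0$ and put $u_y=e^{-2\pi y\Phi(e)}u$ for $0\le y\le S$. These functions satisfy the hypotheses on $u$, and \eqref{loss} holds for them uniformly in $y$ and $t$. Let $t\in[T_1t_\la,T_0t_\la]$. Since $\la^2t_\la\to\infty$, the times $t-y\la^{-2}$ lie in the allowed range, and
\[
 \frac{\rd}{\rd y}F_{t-y\la^{-2}}(u_y)=o(1).
\]
It follows that $|F_t(u)|\le C\sup_p|u_S(p)|+o(1)\le Ce^{-cS}+o(1)$. Let $\la\to0$ and then $S\to\infty$. \qed

\appendix
\section{Estimates on propagators}

We prove Lemma \ref{free}. Put $\zeta=z+\la^2m$ and $M(p)=(e(p)-\zeta)^{-1}$, so that $\im\zeta=\Gamma\asymp\la^2$. By analyticity, the kernel of $M(p)$ on $\bZ^d$ is $O(\la^{-2}e^{-c\la^2|x|})$. The kernel on $\Lambda$ is its periodization. Since $L\ge\la^{-6}$, we may work on $\bZ^d$ at the cost of errors $O(N^{-10})$. We shall use $\int|M|\le C|\log\la|$ and $\int|M|^2\le C\la^{-2}$.

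The Bessel functions of integer order obey $|\mathsf J_n(y)|\le\min\{1,C|y^2-n^2|^{-1/4}\}$ for $y>0$, see \cite[\S\S8.5, 13.74]{Wa}. For $d=2$ and regular $E$, the level set $\{e=E\}$ is a closed convex curve with nonzero curvature. Indeed, with $c_j=\cos2\pi p_j$, the curvature is a nonzero multiple of $(c_1+c_2)(1-c_1c_2)$, and $c_1+c_2=2-E$.

\subsection{Proof of (i)}

Since $\Phi$ is smooth near $\cE$, its Stieltjes transform is Lipschitz up to the real axis there. This gives $|M_{00}-m|\le C|\zeta-E|\le C\la^2$.

For $d\ge3$, the formula $M=i\int_0^\infty e^{-iy(H_0-\zeta)}\rd y$ gives $|M_{0x}|\le\int_0^\infty\prod_j|\mathsf J_{x_j}(y)|\,\rd y$. The Bessel bound implies $\|\mathsf J_n\|_{L^3(0,\infty)}\le C(1+|n|)^{-1/6}$. Apply H\"older's inequality to three of the factors, including the one with the largest $|x_j|$.

For $d=2$, insert a smooth cutoff $\chi(e(p))$ that is supported on regular energies and equals one near $\cE$. The part with $1-\chi$ is uniformly smooth, so its kernel decays rapidly. The other part is $\int b_x(E')(E'-\zeta)^{-1}\rd E'$, where $b_x(E')=\chi(E')\Phi(E')\langle e^{2\pi ip\cdot x}\rangle_{E'}$. For $x\ne0$, stationary phase gives $|b_x|\le C|x|^{-1/2}$, and clearly $|b_x'|\le C|x|$. Subtract $b_x(\re\zeta)$ on the interval $|E'-\re\zeta|\le|x|^{-2}$ and take absolute values outside it. The result is $O(|x|^{-1/2}\log(2+|x|))$.

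\subsection{Proof of (ii)}

The matrix is a convolution with symbol $\la^2I(v)$, where $I(v)=\int M(p)M(p+v)\,\rd p$. We show that $|I(v)|\le C\la^{-7/4}$. Below, $c_0$ is a small constant depending on $\cE$.

Let $d\ge3$. If $v$ is within $c_0$ of $(\frac12,\dots,\frac12)$, then $e(p+v)$ is close to $2d-e(p)$. Since $d\notin\cE$, one of the two factors is bounded at each $p$, and $I(v)=O(|\log\la|)$. For the other $v$ we use
\[
 |I(v)|\le\int_0^\infty\!\!\int_0^\infty e^{-\Gamma(y+y')}\prod_j\big|\mathsf J_0\big(|y+y'e^{2\pi iv_j}|\big)\big|\,\rd y\,\rd y' .
\]
Every argument of $\mathsf J_0$ is at least $|y-y'|$, and one is at least $c(y+y')$. The product is therefore at most $C(y+y')^{-1/2}(1+|y-y'|)^{-1}$. This gives $|I(v)|\le C\la^{-1}|\log\la|$.

Let $d=2$. For $|v|\le c_0$ write $I(v)=\int_0^1\rd y\int(e_y(p)-\zeta)^{-2}\rd p$, with $e_y(p)=(1-y)e(p)+ye(p+v)$. The function $e_y$ has no critical value near $\cE$, so its density of states is uniformly smooth there. Hence $I(v)=O(1)$.

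For $|v|\ge c_0$ consider $b(p)=e(p+v)-e(p)$ along a level curve with energy $E'$ near $\cE$. At a double zero of $b$, the points $p\ne p+v$ lie on the curve and have parallel tangents. By strict convexity their normals are opposite. The curve and its translate then bend in opposite directions, so $b''\ne0$. Compactness gives $|b|+|b'|+|b''|\ge c$, and hence $\langle\mathbf 1(|b|\le\la)\rangle_{E'}\le C\la^{1/2}$. By the Schwarz inequality, the region $|b|\le\la$ contributes at most $C\la^{-1}(\la^{1/2-2})^{1/2}=C\la^{-7/4}$ to $I(v)$. Where $|b|>\la$, one of the two factors is at most $2/\la$. This region contributes $O(\la^{-1}|\log\la|)$.

\subsection{Proof of (iii)}

Again let $b(p)=e(p+v)-e(p)$. By Plancherel's theorem,
\begin{equation}\label{qint}
 q(v)=\frac{\Gamma^2}{2\rho}\int\frac{b(p)^2\,\rd p}{|e(p)-\zeta|^2\,|e(p+v)-\zeta|^2}.
\end{equation}
The symmetries of the energy shell give
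\[
 \langle b^2\rangle_{E'}=\langle\sin^22\pi p_1\rangle_{E'}\sum_j\sin^22\pi v_j
 +\Big\langle\Big(\sum_j(1-\cos2\pi v_j)\cos2\pi p_j\Big)^2\Big\rangle_{E'}.
\]
On the shell, the vectors $(\cos2\pi p_j)_j$ fill a set with nonempty interior in the hyperplane where the coordinates sum to $d-E'\ne0$. So the functions $\cos2\pi p_j$ are linearly independent there. It follows that $\langle b^2\rangle_{E'}\ge c|v|^2$ for $E'$ near $\cE$. Restricting \eqref{qint} to $|e(p)-\re\zeta|\le\Gamma$, we obtain $q(v)\ge c\,\Gamma|v|^2/(\Gamma^2+|v|^2)$. This is the lower bound.

For $v=\xi=o(\Gamma)$ we have $|e(p+\xi)-\zeta|=(1+o(1))|e(p)-\zeta|$ and $b^2=(\xi\cdot\nabla e)^2+O(|\xi|^3)$. Since $\int|E'-\zeta|^{-4}\rd E'=\pi/(2\Gamma^3)$, $\rho\to\pi\Phi(E)$ and $\Gamma/\la^2\to\pi\Phi(E)$,
\[
 q(\xi)=(1+o(1))\frac{\pi^2|\xi|^2\langle\sin^22\pi p_1\rangle_E}{\Gamma}=(1+o(1))\frac{2\pi^2D_E|\xi|^2}{\la^2}.
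\]
By \eqref{stand}, $2t_\la q(\xi)\to\Omega(E)$. \qed

\end{document}
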